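\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathcal A}
\newcommand{\Lang}{\mathcal L}
\newcommand{\cl}[1]{\overline{\mathcal O}_{#1}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Conj}{Conj}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Computing Conjugacies and Automorphism Groups\\ of Arbitrary Substitution Shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the two-sided shift generated by an arbitrary substitution. We do not assume that the substitution is primitive or of constant length, or that all letters grow, and the shift may contain periodic points. We give an algorithm that decides whether two such shifts are topologically conjugate, and that finds all conjugacies between them. Equality is decidable too. This settles two problems raised by B\'eal, Perrin and Restivo. We also show that the automorphism group of every substitution shift is finitely generated and virtually abelian, and we compute it. Finally we extend these results to erasing morphisms.
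\end{abstract}

\section{Introduction}

The subject of this article is the set $\Conj(X_\theta,X_\eta)$ of topological conjugacies between two substitution shifts, and the group $\Aut(X_\theta,\sigma)$. Definitions are given in Section \ref{sec:atyp}.

Coven, Quas and Yassawi \cite{CQY} gave algorithms that compute both objects for primitive substitutions of constant length; see also Coven, Dekking and Keane \cite{CDK}. Durand and Leroy \cite{DL} went on to prove that conjugacy and factorization are decidable for all \emph{minimal} substitution shifts. Less is known without minimality. In constant length, Fagnot's work \cite{Fag} allows one to test whether a given block code is a factor map. For general substitution shifts, B\'eal, Perrin and Restivo \cite{BPR} decided many properties, and left open the decidability of conjugacy and of equality. Bartholdi \cite{Bar} has recently noted that the conjugacy problem has been explored only in the minimal setting.

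We remove all hypotheses on the substitutions. Theorem \ref{thm:conj} gives an algorithm that, for any two substitutions $\theta$ and $\eta$, decides whether $X_\theta$ and $X_\eta$ are conjugate and computes $\Conj(X_\theta,X_\eta)$. It also applies to subshifts of these shifts. In Corollary \ref{cor:eq} we deduce that equality, inclusion and embeddability are decidable. Proposition \ref{prop:erase} extends everything to erasing morphisms, which is the generality of \cite{BPR}. We do not use the results of \cite{DL}, so we also obtain another proof of their theorem on conjugacy. We do not treat factor maps, or non-injective codings of substitution shifts, and we make no claim about running time.

In Theorem \ref{thm:aut} we show that $\Aut(X_\theta,\sigma)$ is always virtually $\Z^d$, we identify $d$, and we compute a presentation. For shifts of linear complexity, Cyr and Kra \cite{CK} showed that finitely generated groups of automorphisms are virtually abelian, and in the minimal case the whole group is virtually cyclic \cite{CQY,CK,DDMP}. Substitution shifts, however, can have quadratic complexity.

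Our starting point is the principle of \cite{CQY} that a conjugacy must preserve a small set of atypical points. In Section \ref{sec:atyp} we find finitely many atypical orbits, which generate all transitive subshifts of $X_\theta$. The problem then becomes one of deciding whether some conjugacy takes a given point $e$ to a given point $e'$.

In Section \ref{sec:conj} we solve this by bounding the radius of such a conjugacy along each tail of $e$ (Theorem \ref{thm:radius}). Like Salo and T\"orm\"a \cite{ST}, and like \cite{CQY,DL}, we examine the conjugacy after many desubstitutions. Those articles rely on primitivity, which makes the words $\theta^n(a)$ comparable in length. Here one such word may stay bounded while others grow polynomially or at different exponential rates. So instead of measuring a word by its length, we measure it by \emph{the place where it first occurs in $e$}. A conjugacy respects this measure, and a form of recognizability that is uniform in $n$ (Proposition \ref{prop:unif}) relates it to the number of level-$n$ tiles that the word meets. The Skolem--Mahler--Lech theorem then brings the resulting identities down from an unknown high level to the first level.

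\section{Atypical orbits of substitution shifts}\label{sec:atyp}

\subsection{Notation}

Let $\A$ be a finite alphabet and $\sigma$ the shift map on $\A^\Z$. A \emph{shift} is a closed set $X\subset\A^\Z$ with $\sigma(X)=X$. Its language is $\Lang_X$, and $p_X(n)$ counts the words of length $n$ in $\Lang_X$. We write $\cl z$ for the orbit closure of $z$, and $\alpha(z)$, $\omega(z)$ for the sets of limit points of $\sigma^k z$ as $k\to-\infty$, $k\to+\infty$. Shifts of the form $\cl z$ are called \emph{transitive}. A block code $f$ has \emph{radius} $R$ if $f(z)_v$ depends only on $z[v-R,v+R]$.

A \emph{substitution} $\theta$ sends letters to non-empty words; put $\|\theta\|=\max_a|\theta(a)|$. The shift $X_\theta$ consists of the points each of whose words occurs in some $\theta^n(a)$. A letter $a$ is \emph{growing} if $|\theta^n(a)|\to\infty$, and \emph{bounded} otherwise.

Having fixed $X=X_\theta$, we shall often replace $\theta$ by a power \emph{without changing $X$}. There is then a known finite set $W$ of words such that every word of $\Lang_X$ occurs in some $\theta^m(w)$ with $w\in W$. The following conditions hold for a computable power of $\theta$, and persist under further powers. We assume them throughout.
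\begin{itemize}
\item[(N1)] If $a$ is growing then $|\theta(a)|\ge2$, and hence $|\theta^n(a)|>n$.
\item[(N2)] If $a$ is bounded then $\theta^2(a)=\theta(a)$.
\item[(N3)] The maps sending a growing letter $a$ to the first, and to the last, growing letter of $\theta(a)$ are idempotent.
\item[(N4)] For each non-empty word $u$ we have $|\theta^n(u)|\sim\beta n^d\lambda^n$, where the integer $d\ge0$ and the algebraic numbers $\beta>0$, $\lambda\ge1$ are computable. If $\lambda=1$, then $|\theta^n(u)|$ eventually equals a computable polynomial in $\Q[n]$.
\end{itemize}
The last is a standard consequence of Perron--Frobenius theory; see \cite{SS}.

\subsection{Background results}

\begin{theorem}\label{thm:back}
Let $X=X_\theta$.
\begin{enumerate}
\item We have $\theta(X)\subset X$, and each $z\in X$ equals $\sigma^j\theta(y)$ for some $y\in X$ and $0\le j<|\theta(y_0)|$. If $z$ is not periodic, the pair $(j,y)$ is unique \cite{BSTY}.
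\item $X$ has finitely many subshifts \cite{BSTY,BPR}.
\item $\Lang_X$ is decidable, and the points of $X$ having only bounded letters lie in finitely many orbits \cite{BPR}.
\item The periodic points of $X$ form a finite, computable set \cite{KS}.
\end{enumerate}
\end{theorem}

\begin{theorem}[Carton and Thomas \cite{CT}]\label{thm:CT}
Given words $w,u$ and a B\"uchi automaton, one can decide whether the automaton accepts $w\,u\,\theta(u)\,\theta^2(u)\cdots$.
\end{theorem}

In particular one can list the words of a given length that occur, or that occur infinitely often, in such a sequence.

\begin{theorem}[Skolem, Mahler, Lech; see \cite{EPSW}]\label{thm:SML}
Let $\lambda_1,\dots,\lambda_k$ be non-zero complex numbers with no $\lambda_i/\lambda_j$, $i\neq j$, a root of unity, and let $q_1,\dots,q_k$ be polynomials. If $\sum_j q_j(n)\lambda_j^n$ vanishes for infinitely many $n\ge1$, then it vanishes for all $n$.
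\end{theorem}

Given $z\in X$, choose $z^0=z,z^1,z^2,\dots$ in $X$, with each $z^n$ written as a shift of $\theta(z^{n+1})$. This cuts $z$ into \emph{$n$-tiles}, the tile of index $i$ being the image under $\theta^n$ of the letter $z^n_i$. Let $[v]_n$ be the index of the $n$-tile containing the position $v$. The map $v\mapsto[v]_n$ is monotone and does not increase distances.

\begin{definition}
The \emph{$n$-span} of an interval $[v,w]$ in $z$ is $[w]_n-[v]_n$. The \emph{$(n,L)$-type} of $v$ in $z$ consists of the word $z^n\big[[v]_n-L,[v]_n+L\big]$ and the offset of $v$ in its $n$-tile.
\end{definition}

If $z$ is not periodic, then tiles, spans and types do not depend on any choice.

\begin{lemma}\label{lem:aper}
If $z\in X$ and $\theta(z)$ is periodic, then $z$ is periodic.
\end{lemma}

\begin{proof}
The sets $X_k=\{y\in X:\theta^k(y)\text{ is periodic}\}$ form an increasing sequence of subshifts, so $X_k=X_{k+1}$ for some $k$. Since $z^k\in X_{k+1}$, we have $z^k\in X_k$.
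\end{proof}

\subsection{Breaks}

Fix a common period $P\geq1$ of the periodic points of $X$. A position $v$ is a \emph{break} of $z$ if $z_v\ne z_{v+P}$. Thus a point of $X$ is periodic exactly when it has no breaks.

Several constants below exist by compactness, and have a defining property that can be tested on the words of $\Lang_X$ of a known length. Such constants can be computed by trial. Here are the first three.
\begin{itemize}
\item[(B1)] There is $c_0\ge P$ such that each word of $\Lang_X$ with period $P$ and length at least $c_0$ occurs in a periodic point of $X$. Its images under all $\theta^n$ then have period $P$.
\item[(B2)] For each $C$ there is $N$ such that any $N$ consecutive positions of a point of $X$, all within $C$ of breaks, carry a growing letter.
\item[(B3)] For all $L,\Delta$ there is $M$ such that the $(1,L)$-type of a position $v$ within $\Delta$ of a break is determined by $z[v-M,v+M]$.
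\end{itemize}
Indeed, if (B2) failed then $X$ would contain an infinite minimal shift on the bounded letters, contrary to Theorem \ref{thm:back}(3), while (B3) follows from Theorem \ref{thm:back}(1).

By (B1), if $v$ is a break of $z$ then $[v]_n$ is within $c_0$ of a break of $z^n$. The next lemma says that bounded errors, made while following a break from level to level, do not accumulate.

\begin{lemma}\label{lem:drift}
For each $C$ there is a computable $K$ with the following property. Let $v_k$ be a break of $z^k$ for $0\le k\le n$. Suppose that, for $k<n$, the letter of $z^{k+1}$ whose image contains $v_k$ lies within $C$ of $v_{k+1}$. Then $|v_n-[v_0]_n|\le K$.
\end{lemma}

\begin{proof}
Let $d_k=|v_k-[v_0]_k|$. The ancestors in $z^k$ of $v_0,\dots,v_k$ lead from $[v_0]_k$ to $v_k$ in steps of size at most $C$, and each is within $c_0$ of a break. Take $N$ from (B2) for $C+c_0$. The half-open interval between $[v_0]_k$ and $v_k$ carries at least $\lfloor d_k/N\rfloor$ growing letters. Applying $\theta$ to it gives
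\[
d_k+\lfloor d_k/N\rfloor\le d_{k-1}+(C+2)\|\theta\|.
\]
As $d_0=0$, induction gives $d_k\le N(C+2)\|\theta\|$.
\end{proof}

\begin{corollary}\label{cor:breaks}
There is a computable $c$ such that, for all $z$ and $n$, each of the sets $\{[v]_n: v\text{ a break of }z\}$ and $\{\text{breaks of }z^n\}$ lies within distance $c$ of the other.
\end{corollary}

\begin{proof}
One half was noted above. By Lemma \ref{lem:aper} and compactness, there is $C$ such that $\theta(y)$ has a break in $[-C,C]$ whenever $y\in X$ has a break at $0$. So from a break $v_n$ of $z^n$ we can choose $v_{n-1},\dots,v_0$ as in Lemma \ref{lem:drift}.
\end{proof}

The next proof uses the description of long words of bounded letters that goes back to Pansiot \cite{Pan}.

\begin{lemma}\label{lem:grow}
There is a computable $N_1\ge c_0$ such that, if $z^n$ has period $P$ on an interval of length $N_1$, then the image of this interval lies in an interval of length at least $n+P$ on which $z$ has period $P$.
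\end{lemma}

\begin{proof}
If the interval carries a growing letter, use (B1) and (N1). Suppose that it does not. The conclusion depends only on finitely many letters of $z^n$. So we may replace $z^n$ by a word $\theta^m(\#w\#)$, where $w\in W$ and $\#\mapsto\#\#$ is a new letter.

Call the word between two consecutive growing letters a \emph{gap}. The image of a gap lies in a gap, its \emph{child}. Every gap descends from one of the finitely many gaps in the words $\#w\#$ and $\theta(a)$. By (N3), all proper descendants of a gap have the same neighbouring letters $a$ and $b$. Let $u_1$ be the longest suffix of $\theta(a)$, and $u_3$ the longest prefix of $\theta(b)$, made of bounded letters. Put $x=\theta(u_1)$ and $y=\theta(u_3)$. By (N2), the descendant in generation $k+2$ is
\[
u_1\,x^k\,u_2\,y^k\,u_3,
\]
where $\theta$ fixes $x$, $u_2$ and $y$ letter by letter. The words $u_1,x,u_2,y,u_3$ come from a computable finite list.

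If $N_1$ is large in terms of this list, our interval meets $x^k$ in at least $|x|+P$ letters, or likewise for $y^k$. In the first case $x^\infty$ has period $P$. The image of the interval has period $P$ by (B1), and shares at least $P$ letters with $x^{k+n}$. Their union is the required interval. The second case is the same.
\end{proof}

Tiles of bounded letters are short. Even so, at a break, a type determines a long word.

\begin{lemma}\label{lem:expand}
There is a computable $L_0$ such that the $(n,L_0)$-type of a break $v$ of $z$ determines $z[v-n,v+n]$.
\end{lemma}

\begin{proof}
Take $N$ from (B2) for $C=N_1$, and let $L_0=P+N+N_1$ and $i=[v]_n$. We treat $z[v,v+n]$; the left side is similar. If $z^n(i,i+L_0]$ contains a growing letter, we are done by (N1). Otherwise some $j\in(i+P,i+P+N]$ is further than $N_1$ from all breaks of $z^n$, so that $z^n[j,j+N_1)$ has period $P$. The type determines $z$ from $v$ to the end of the image of this word. By Lemma \ref{lem:grow}, in any point with this type that image extends to an interval of period $P$ and length at least $n+P$. This interval starts to the right of the break $v$, so it reaches $v+n$.
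\end{proof}

\subsection{Counting subshifts and atypical orbits}

For a subshift $Z\subset X$, let $\theta_*(Z)$ be the set of shifts of points of $\theta(Z)$. By Theorem \ref{thm:back}, $\theta_*$ maps the finite set of subshifts onto itself, so it is a permutation.

\begin{lemma}\label{lem:sub}
Let $L_1=2L_0+1$. If $Z,Z'$ are subshifts of $X$ and all words of length $L_1$ in $\Lang_Z$ belong to $\Lang_{Z'}$, then $Z\subset Z'$.
\end{lemma}

\begin{proof}
Let $z\in Z$, and let $n$ be large with $\theta_*^n=\mathrm{id}$. If $z$ has a break $v$, then $z^n\in Z$, so the $(n,L_0)$-type of $v$ occurs in a point of $\theta_*^n(Z')=Z'$. By Lemma \ref{lem:expand}, $z[v-n,v+n]\in\Lang_{Z'}$. If $z$ is periodic, apply $\theta^n$ to a point of $Z'$ containing a word of $z$ of length $N_1$. By Lemma \ref{lem:grow}, $\Lang_{Z'}$ contains a word of $z$ of length $n$. In both cases $z\in Z'$.
\end{proof}

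So $X$ has at most $2^{p_X(L_1)}$ subshifts, each of which is specified by its words of length $L_1$. After passing to a computable power, we assume that $\theta_*=\mathrm{id}$.

\begin{lemma}\label{lem:first}
Let $U\subset X$ be a clopen set of points that have a break at $0$. Then at most $p_X(L_1)$ orbits make a first visit to $U$, and at most $p_X(L_1)$ make a last visit.
\end{lemma}

\begin{proof}
Suppose that more than $p_X(L_1)$ points $z\in U$ satisfy $\sigma^kz\notin U$ for all $k<0$, and select $p_X(L_1)+1$ of them. Choose $n$ so that the coordinates in $[-n,n]$ distinguish these points and determine membership of $U$. Two of the points have the same word in the $(n,L_0)$-type of $0$. By Lemma \ref{lem:expand} their offsets differ. By the same lemma, the point with the larger offset visits $U$ at a negative time, a contradiction. Last visits are treated in the same way.
\end{proof}

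\begin{definition}
A point $z$, with orbit closure $C$, is \emph{atypical} if
\begin{enumerate}
\item[(a)] $z$ is periodic; or
\item[(b)] $\alpha(z)\ne C$ or $\omega(z)\ne C$; or
\item[(c)] $C$ is minimal, and some $z'\in C\setminus\{z\}$ has $z'_v=z_v$ for all large $v$.
\end{enumerate}
\end{definition}

A conjugacy defined on $\cl z$ takes an atypical point $z$ to an atypical point.

\begin{proposition}\label{prop:atyp}
Every transitive subshift $C$ of $X$ is the orbit closure of an atypical point. The number of atypical orbits has a computable bound, and a computable power of $\theta$ maps each of them into itself.
\end{proposition}

\begin{proof}
For each $C$ we find, and count, the atypical orbits with closure $C$. There is nothing to do if $C$ is finite.

Suppose that $C$ is not minimal. The union $Z$ of its proper subshifts is a non-empty subshift, and $C\setminus Z$ is the set of points with orbit closure $C$. Choose $U$ as in Lemma \ref{lem:first}, meeting $C$ and disjoint from $Z$. An orbit in $C\setminus Z$ is atypical exactly when it makes a first or a last visit to $U$, so there are at most $2p_X(L_1)$ such orbits. To see that one exists, take any dense orbit in $C$. It avoids $U$ for arbitrarily long times. If it makes no last visit, then the visits that end these absences accumulate at a first visit.

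Suppose that $C$ is infinite and minimal. Like every infinite shift, it contains a right asymptotic pair. By Lemma \ref{lem:grow}, $\Lang_C$ has no word of period $P$ and length $N_1$. So by (B2) there is a computable $N$ such that each word of length $N$ in $\Lang_C$ contains a growing letter. Let $m_n$ be the least value of $|\theta^n(a)|$ over the growing letters $a$ of $C$. For any such $a$, each letter $b$ of $C$ occurs in some $\theta^k(a)$ with $k\le|\A|$, so $|\theta^n(b)|\le\|\theta\|^{|\A|}m_n$. A word of length $m_n$ meets at most $N+1$ of the $n$-tiles. Hence
\[
p_C(m_n)\le\kappa m_n,\qquad\text{where }\kappa=p_X(N+1)\|\theta\|^{|\A|},
\]
and $p_C(m+1)-p_C(m)\le\kappa$ for infinitely many $m$. We finish by counting left extensions, as in \cite{CQY,DDMP}. A family of $k\geq2$ mutually right asymptotic orbits contributes at least $k-1$ to $p_C(m+1)-p_C(m)$ for all large $m$, and the contributions of different asymptotic classes add. So $C$ has at most $2\kappa$ atypical orbits.

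Finally, $\theta$ maps orbits to orbits, injectively by Theorem \ref{thm:back}(1), Lemma \ref{lem:aper} and the assumption $\theta_*=\mathrm{id}$. It leaves $\cl z$, $\alpha(z)$ and $\omega(z)$ unchanged, and it takes asymptotic orbits to asymptotic orbits. So it permutes the atypical orbits.
\end{proof}

From now on we assume that $\theta$ fixes every atypical orbit. Fixed orbits are described in \cite{BPR}; we prove the version that we need.

\begin{lemma}\label{lem:E}
One can compute a finite set $E_X\subset X$ that meets every atypical orbit, such that each non-periodic $e\in E_X$ satisfies $e=\sigma^j\theta(e)$ with $0\le j<|\theta(e_0)|$. The right tail of each $e\in E_X$ is given explicitly, as an eventually periodic sequence or in the form $w\,u\,\theta(u)\,\theta^2(u)\cdots$, and symmetrically for the left tail.
\end{lemma}

\begin{proof}
Let $e$ be atypical and not periodic. We may take $e^n=e$ for all $n$, with the same shift at each level. Let $s(i)$ be the first position of the $1$-tile of index $i$. For a break $v$, the sequence $[v]_n$ is an orbit of a monotone map, and so is monotone. Suppose that it tends to $-\infty$. Then the non-decreasing function $s(i)-i$ is positive, so it equals a constant $d>0$ near $-\infty$. There $\theta(e_i)=e_{i+d}$, so $e_{i+d}=e_{i+2d}$ by (N1) and (N2). Thus $e$ has no breaks near $-\infty$, contradicting Corollary \ref{cor:breaks}. The limit $+\infty$ is excluded similarly. So, after shifting $e$, we have $[v]_n=0$ for large $n$. Then $e=\sigma^j\theta(e)$ with $0\le j<|\theta(e_0)|$, and $e$ has a break in $[-c,c]$.

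Let $L=c+L_0$. List the pairs $(w,j)$ where $w=w_{-L}\cdots w_L\in\Lang_X$ has a break in $[-c,c]$, where $0\le j<|\theta(w_0)|$, and where $T=\sigma^j\theta$ maps the cylinder of $w$ into itself. Let $z\in X$ be in this cylinder. If the image of $w$ under $T$ extends beyond position $L$ by a non-empty word $u$, then the right tail of $T^nz$ converges to $w\,u\,\theta(u)\cdots$. Otherwise $T$ fixes the letters $w_1,\dots,w_L$ in place. As in Lemma \ref{lem:expand}, $w(c+P,L]$ then contains a word of period $P$ and length $N_1$, and by Lemma \ref{lem:grow} the right tail converges to its periodic continuation. The left tail is similar. So the cylinder contains exactly one $T$-fixed point of $X$, and we know it explicitly. Let $E_X$ consist of these points and the periodic points.
\end{proof}

By Theorem \ref{thm:CT} and Lemma \ref{lem:sub}, we can now list the transitive subshifts of $X$, compute their languages, and decide inclusions among them and the sets $\alpha(e),\omega(e)$ for $e\in E_X$.

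\section{Conjugacies of substitution shifts}\label{sec:conj}

\subsection{Recognizability at all levels}

We first show that the end of a long periodic stretch can be recognized at every level from a word of fixed length. Let $F$ be the set of points of $X$ whose last break is at $0$. These points are atypical, so $F$ is finite and computable, and $\theta$ fixes their orbits. The same holds for the set of points whose first break is at $0$. Choose $M_0$ so that the coordinates in $[-M_0,M_0]$ distinguish the points of each of the two sets.

\begin{lemma}\label{lem:ends}
For each $L$ there is a computable $N$ such that the following holds for all $n$. Let $v$ be a break of both $z$ and $\tilde z$, and let these points agree on $[v-M_0,v+M_0]$. Suppose that in each of them the interval from $v$ to the next break has $n$-span at least $N$, or there is no next break. Then $v$ has the same $(n,L)$-type in both. The same is true with ``previous'' in place of ``next''.
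\end{lemma}

\begin{proof}
Put $L'=L+M_0+2c+P$. By compactness there is $N>2c$ such that a point with a break at $0$ and none in $(0,N-2c)$ agrees on $[-L',L']$ with a point of $F$. By Corollary \ref{cor:breaks}, $z^n$ has a break $i$ within $c$ of $[v]_n$ and none in $(i,i+N-2c)$. So $\sigma^iz^n$ agrees on $[-L',L']$ with some $y\in F$.

Now $v$ is the last break of $z$ in the tiles with indices in $[i-c,i+c]$. By Corollary \ref{cor:breaks}, the last break of $\theta^n(y)$ lies in the tiles with indices in $[-c,c]$. So these two breaks have the same $(n,L+M_0)$-type. Since $\theta^n(y)$ is a shift of $y$, this is the type of $0$ in $y$. In particular $z[v-M_0,v+M_0]=y[-M_0,M_0]$, so $\tilde z$ gives rise to the same $y$.
\end{proof}

\begin{proposition}\label{prop:unif}
There are computable $M\ge M_0+P$ and $K$ such that the following holds for all $n$. Let $v\le w$ be breaks of $z$, and let $z,\tilde z\in X$ agree on $[v-M,w+M]$. Then each $n$-tile of $z$ with index in $\big[[v]_n+K,[w]_n-K\big]$ is an $n$-tile of $\tilde z$, in the same place and from the same letter. In particular, the $n$-spans of $[v,w]$ in $z$ and in $\tilde z$ differ by at most $2K$.
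\end{proposition}

\begin{proof}
Let $\Delta=(c+P+1)\|\theta\|$, and take $M\ge M_0+\Delta+P$ from (B3) with $L=P$. We claim that the $1$-tiles meeting $[v,w]$ are common to $z$ and $\tilde z$. By (B3), this is true of the tile containing $v$ and of the $P$ tiles before it. Proceed to the right, and let the next tile start at $u\le w$. If $u$ is within $\Delta$ of a break, use (B3) again. Otherwise, by Corollary \ref{cor:breaks}, in both points this tile comes from the same letter as the tile $P$ places earlier. This proves the claim. Index $\tilde z^1$ so that the common tiles have the same indices.

Take $N$ from Lemma \ref{lem:ends} for $L=M+c$, put $C=M+2c+N$, and suppose that $[w]_1-[v]_1>2C$. We claim that there are breaks $v_1\le w_1$ of $z^1$, within $C$ of $[v]_1$ and $[w]_1$ respectively, such that $z^1$ and $\tilde z^1$ agree on $[v_1-M,w_1+M]$.

Let $J$ be the interval of $N+1$ indices ending at $[w]_1-M-c$. If some break $u$ of $z$ has $[u]_1\in J$, then $z^1$ and $\tilde z^1$ agree from $[v]_1$ to $[u]_1+M+c$. Otherwise let $u\le w$ be the first break with $[u]_1$ beyond $J$. The previous break lies in $[v,w]$, and the interval from it to $u$ has $1$-span at least $N$ in both points. By Lemma \ref{lem:ends}, we again have agreement up to $[u]_1+M+c$. In either case let $w_1$ be a break of $z^1$ within $c$ of $[u]_1$. Choosing $v_1$ symmetrically proves the claim.

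Now iterate. Lemma \ref{lem:drift} gives $K_0$ such that the resulting breaks $v_k,w_k$ of $z^k$ stay within $K_0$ of $[v]_k,[w]_k$. Put $K=K_0+C+1$. If $[w]_n-[v]_n<2K$ there is nothing to prove. Otherwise the span condition holds at every step up to level $n$, and the tiles with indices in $[v_n,w_n]$ are common. The last statement follows by symmetry.
\end{proof}

We can now detect equality of types by looking at words between breaks.

\begin{lemma}\label{lem:type}
For each $L$ there is a computable $L^*$ such that the following holds for all $n$. Let $z,\tilde z\in X$ both have a break at $0$. Suppose that they agree on $[v-M,w+M]$ whenever $v\le0\le w$ are breaks of one of them and $[v,w]$ has $n$-span at most $L^*$ in that point. Then $0$ has the same $(n,L)$-type in both.
\end{lemma}

\begin{proof}
Take $N$ from Lemma \ref{lem:ends} for $K+2L$, and let $L^*=2(3K+L+N)$. Let $v$ and $w$ be the first and last breaks $u$ of $z$ with $|[u]_n-[0]_n|<K+L$. Let $v^-$ be the break before $v$, and $w^+$ the break after $w$; these may be infinite. If $[v^-,v]$ and $[w,w^+]$ both have $n$-span less than $N+2K$, apply the hypothesis and Proposition \ref{prop:unif} to $[v^-,w^+]$.

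Otherwise, say $[w,w^+]$ has $n$-span at least $N+2K$ in $z$. By hypothesis the points agree on $[-M,w+M]$. So $w$ is a break of $\tilde z$, and $[0,w]$ has $n$-span less than $3K+L$ in $\tilde z$. Let $\tilde w^+$ be the next break of $\tilde z$. If $[w,\tilde w^+]$ had $n$-span less than $N$ in $\tilde z$, the points would agree on $[-M,\tilde w^++M]$. Then $w^+=\tilde w^+$, and the two spans of $[w,w^+]$ would differ by more than $2K$, which is impossible. So Lemma \ref{lem:ends} applies, and $w$ has the same $(n,K+2L)$-type in both points. The result follows.
\end{proof}

\subsection{Comparing two substitutions}\label{sub:compare}

Let $X=X_\theta$ and $Y=X_\eta$. We use the same $P$ for both, and take $c,L_0,M,K$ large enough for both. In this subsection and the next we fix $e\in E_X$ and $e'\in E_Y$ whose right tails have infinitely many breaks, and we suppose that
\[
\Phi:\cl e\to\cl{e'}\quad\text{is a conjugacy with}\quad\Phi(e)=e'.
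\]
Let $R$ be a radius for both $\Phi$ and $\Phi^{-1}$. Each break of $e$ is within $R$ of a break of $e'$, and conversely. The number $R$ is unknown. \emph{Computable constants are computed from $\theta,\eta,e,e'$ alone, whereas the meaning of ``for large $n$'' may depend on $R$.}

We have $e^n=e$ and $[0]_n=0$ for all $n$. Let $s(i)$ be the first position of the $1$-tile of index $i$ in $e$, so that the $n$-tile of index $i$ starts at $s^n(i)$. Let $t$ and $[\,\cdot\,]'_m$ be the corresponding maps for $\eta$ and $e'$. Choose $i_0>0$ with $s(i_0)>i_0$ and $t(i_0)>i_0$, and put
\[
\ell_n=s^n(i_0),\qquad \ell'_m=t^m(i_0).
\]
By (N2), $e[\ell_0,\ell_1)$ contains a growing letter, so $\ell_{n+1}-\ell_n\to\infty$. The same holds for $\ell'_m$.

Call a function $m=m(n)\to\infty$ \emph{compatible} if for each $I$ there is a computable $I'$ such that
\[
s^n(I)+R\le t^m(I')\quad\text{and}\quad t^m(I)+R\le s^n(I')\qquad\text{for large }n.
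\]
The next proof is suggested by the way Constantinescu and Ilie \cite{CI} count Lempel--Ziv factors of fixed points.

\begin{lemma}\label{lem:interleave}
There is a computable $H$ such that, for large $m$, the interval $[\ell'_m,\ell'_{m+1})$ contains at most $H$ of the numbers $\ell_n$, and symmetrically. The function $m(n)$ defined by $\ell'_m\le\ell_n<\ell'_{m+1}$ is compatible.
\end{lemma}

\begin{proof}
Choose a break $i_1\ge i_0+c+M$ of $e$, and put $i=i_1+c+K$. As the tail is not eventually periodic, we can find a break $i_2$ such that $x=e[i,i_2-c-K]$ is longer than $i$ and has no period $\le i$. Choose $J$ with $\ell_J>i_2+c+M$. We claim that $e[\ell_n,\ell_{n+J})$ has no occurrence starting in $[0,\ell_n)$. Otherwise, apply Proposition \ref{prop:unif} to breaks $v,w$ with $[v]_n,[w]_n$ within $c$ of $i_1,i_2$. It shows that $x$ also occurs in $e^n=e$ at an index in $[0,i)$, so that $x$ has a period $\le i$.

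Choose $k$ so that every letter of $e'[i_0,\infty)$ occurs in $e'[i_0,\ell'_k)$. The interval $[\ell'_m,\ell'_{m+1})$ is a union of $h=\ell'_{k+1}-\ell'_k$ tiles of $e'$ of level $m-k$, each of which also occurs at an earlier positive position. Trim one of these $h$ intervals by $R$ at each end. Applying $\Phi^{-1}$, the word of $e$ on what remains also occurs earlier. By the claim, the trimmed interval contains at most $J$ of the $\ell_n$. So the bound $h(J+2)$ holds for large $m$. The symmetric bound is proved in the same way.

It follows that $\ell'_{m+j}\le\ell_{n+Hj}$ and $\ell_{n+j}\le\ell'_{m+1+Hj}$ for all $j\ge0$ and large $n$. Compatibility follows because $\ell_{n+j}=s^n(\ell_j)$ and $\ell'_{m+j}=t^m(\ell'_j)$, and because increasing $j$ by one absorbs $R$.
\end{proof}

The following lemma is the main step. It says that at high levels $\Phi$ has a computable radius, when measured in tiles.

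\begin{lemma}\label{lem:transfer}
Let $m=m(n)$ be compatible. For each $L'$ there are computable $L\ge L_0$ and $I$ such that the following holds for large $n$. Let $v,w\ge s^n(I)$ be breaks of $e$ with the same $(n,L)$-type, and let $v+\delta$ be a break of $e'$ with $|\delta|\le R$. Then $v+\delta$ and $w+\delta$ have the same $(m,L')$-type in $e'$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:expand}, $w+\delta$ is also a break of $e'$. Take $L^*$ from Lemma \ref{lem:type} for $\eta$ and $L'$. By compatibility, choose $I$ so that $[v+\delta]'_m,[w+\delta]'_m\ge i_0+L^*$. Let $v_1'\le v+\delta\le v_2'$ be breaks of $e'$ with $m$-span at most $L^*$. By Lemma \ref{lem:type} and the symmetry between $v$ and $w$, it suffices to show that the word $e'[v_1'-M,v_2'+M]$ is repeated after translation by $w-v$.

Choose breaks $v_1\le v\le v_2$ of $e$ within $R$ of $v_1',v_2'$ respectively. The word
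\[
e'\big[[v_1']'_m-L_0,\,[v_2']'_m+L_0\big]
\]
has bounded length. By Theorem \ref{thm:CT}, there is a computable $I_1$ such that it has an occurrence in which the indices $[v_1']'_m$ and $[v_2']'_m$ are moved into $[i_0,I_1)$. Apply $\eta^m$ and Lemma \ref{lem:expand}. We obtain an occurrence of $e'[v_1'-m,v_2'+m]$ in which $v_1'$ and $v_2'$ are moved into $[\ell'_m,t^m(I_1))$.

Now apply $\Phi^{-1}$. For large $n$, the same translation gives an occurrence of $e[v_1-M,v_2+M]$ in $e$. By compatibility it moves $v_1$ and $v_2$ into $[0,s^n(I_2))$, with $I_2$ computable. The translated interval has $n$-span at most $I_2$. By Proposition \ref{prop:unif}, $[v_1,v_2]$ has $n$-span at most $I_2+2K$.

Put $L=I_2+2K+L_0$. Since $v$ and $w$ have the same $(n,L)$-type, Lemma \ref{lem:expand}, applied at $v_1$ and $v_2$, shows that $e[v_1-n,v_2+n]$ is repeated after translation by $w-v$. For $n\ge M+2R$, applying $\Phi$ completes the proof.
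\end{proof}

Next we synchronize the substitutions. The multiplicative dependence that appears in the proof is an instance of Durand's form of Cobham's theorem \cite{Dur}.

\begin{proposition}\label{prop:rates}
One can compute $p,q\ge1$ such that, when $\theta,\eta$ are replaced by $\theta^{p},\eta^{q}$, or by any common power of these, the function $m(n)=n$ is compatible.
\end{proposition}

\begin{proof}
Let $m=m(n)$ be as in Lemma \ref{lem:interleave}. By (N4), $\ell_n\sim\beta n^d\lambda^n$ and $\ell'_m\sim\beta'm^{d'}\mu^m$. We have $m\asymp n$ and $\ell_n\asymp\ell'_m$. So either $\lambda=\mu=1$ and $d=d'$, or else $\lambda,\mu>1$.

Take $L,I$ from Lemma \ref{lem:transfer} for $L'=0$. Find breaks $i_2>i_1\ge\max(I+c,i_0)$ of $e$ that are the centres of equal words of radius $L+c$, and such that $[i_1,i_2)$ contains some $[\ell_k,\ell_{k+1})$. With $u=e[i_1,i_2)$ we have $|\theta^n(u)|\asymp\ell_{n+1}-\ell_n$. If $v$ is a break with $[v]_n$ within $c$ of $i_1$, then $v+|\theta^n(u)|$ is a break with the same $(n,L)$-type. By Lemma \ref{lem:transfer}, the corresponding breaks of $e'$ have equal offsets in their $m$-tiles. By compatibility, these tiles have computably bounded indices. So there is a computable finite set $\mathcal U$ of words such that, for large $n$,
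\begin{equation}\label{eq:lengths}
|\theta^n(u)|=|\eta^{m}(u_n')|\quad\text{with }u_n'\in\mathcal U.
\end{equation}

Suppose that $\lambda=\mu=1$. Then $m/n\to\gamma$, where $\gamma^d=\beta/\beta'\in\Q$. Along a subsequence where $u_n'$ is constant, the two sides of \eqref{eq:lengths} are rational polynomials of degree $d-1$, in $n$ and in $m$ respectively. So $\gamma^{d-1}\in\Q$, and $\gamma$ is a rational number $q/p$. Then $\ell_{pn}$ and $\ell'_{qn}$ are eventually polynomials with the same leading term.

Suppose that $\lambda,\mu>1$. Then $m/n\to\log\lambda/\log\mu$. Each $u'$ that occurs infinitely often in \eqref{eq:lengths} satisfies $|\eta^m(u')|\sim\beta_{u'}m^{d'}\mu^m$ for some $\beta_{u'}>0$. Taking logarithms, the sequence
\[
x_n=n\log\lambda+(d-d')\log n
\]
has at most $|\mathcal U|$ limit points modulo $\log\mu$. The set of limit points is invariant under rotation by $\log\lambda$. So $\lambda^p=\mu^q$ for some $p\le|\mathcal U|$ and some $q$. Now $x_{pn}\equiv(d-d')\log(pn)$, which is dense modulo $\log\mu$ unless $d=d'$. Hence $\ell_{pn}/\ell'_{qn}$ has a computable positive limit.

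In both cases there is a computable $H$ with $\ell_{p(n-H)}\le\ell'_{qn}\le\ell_{p(n+H)}$ for large $n$, and the result follows.
\end{proof}

\subsection{Bounding the radius}

Replace $\theta,\eta$ by $\theta^p,\eta^q$. Then pass to a computable common power so that the nilpotent parts of the two incidence matrices vanish, and so that, among the non-zero eigenvalues of both matrices together, no quotient of two distinct ones is a root of unity. By Theorem \ref{thm:SML}, an equality $|\theta^n(u)|=|\eta^n(u')|$ that holds for infinitely many $n$ now holds for all $n\ge1$. The maps $s,t$ and all constants refer to these powers.

\begin{theorem}\label{thm:radius}
There are computable $I\ge i_0$, $R_0$ and $B$ such that
\begin{enumerate}
\item some block code $f$ of radius $R_0$ satisfies $f(e)_v=e'_v$ for all $v\ge I$, and
\item $|s(v)-t(v)|\le B$ for all $v\ge I$.
\end{enumerate}
\end{theorem}

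\begin{proof}
We increase the computable threshold $I$ finitely many times without comment.

For a break $i\ge i_0+c$ of $e$, let $v_n(i)$ be the first break $v$ of $e$ with $|[v]_n-i|\le c$. Let $v'_n(i)$ be the first break of $e'$ within $R$ of $v_n(i)$. By compatibility, for large $n$ the index $[v_n'(i)]'_n$ lies between $0$ and a computable function of $i$. By a diagonal argument, there is an infinite set of $n$ along which, for every $i$, this index is eventually a constant $D(i)$. Note that $D(i)$ is within $c$ of a break of $e'$.

\smallskip\noindent\emph{Claim.} For each $L'$ there are computable $L\geq P$ and $I$ such that, if breaks $i,j\ge I$ of $e$ are the centres of equal words of radius $L$, then $D(i)$ and $D(j)$ are the centres of equal words of radius $L'$ in $e'$, and
\begin{equation}\label{eq:offset}
s^n(i)-t^n(D(i))=s^n(j)-t^n(D(j))\qquad\text{for all }n\ge1.
\end{equation}

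Indeed, increase the constants of Lemma \ref{lem:transfer} by $c+P$. Then $v_n(j)-v_n(i)=s^n(j)-s^n(i)$, and these two breaks have equal types as that lemma requires. For large $n$, Lemma \ref{lem:expand} gives $v'_n(i)-v_n(i)=v'_n(j)-v_n(j)$. So $v'_n(i)$ and $v_n'(j)$ have the same $(n,L')$-type. This gives the first assertion, and gives $s^n(j)-s^n(i)=t^n(D(j))-t^n(D(i))$ for infinitely many $n$. By our choice of powers, the equality holds for all $n\ge1$. The claim is proved.

\smallskip
Take $L'=0$. Every word of radius $L$ that is centred at a break $i\ge I$ is also centred at such a break below a computable bound, and there $D$ is computably bounded. So \eqref{eq:offset} gives a computable $C$ with
\begin{equation}\label{eq:C}
|s^n(i)-t^n(D(i))|\le C\qquad\text{for $n=1,2$ and all breaks }i\ge I.
\end{equation}
By Corollary \ref{cor:breaks}, each break of $e$ is within $(c+1)\|\theta\|$ of $s(i)$ for some break $i$, and $t(D(i))$ is within $(2c+1)\|\eta\|$ of a break of $e'$. Combine this with \eqref{eq:C}, and then repeat the argument for $\Phi^{-1}$. We obtain a computable $\Delta_0$ such that, beyond $I$, each break of either point is within $\Delta_0$ of a break of the other.

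We now prove (2). For a break $i\ge I$, \eqref{eq:C} gives $|s(s(i))-t(s(i))|\le C+C\|\eta\|$. So $s-t$ is computably bounded within $\Delta_0$ of the breaks of $e$. On each remaining interval, $e$ and $e'$ have period $P$, and so do the increments of $s-t$. There $s-t$ is within a computable distance of an affine function, so the bounds at the two ends give a bound throughout.

For (1), we first show that for each $\Delta$ there is a computable $R(\Delta)$ such that, for $v\geq I$ within $\Delta$ of a break of $e$, the word $e[v-R(\Delta),v+R(\Delta)]$ determines $e'_v$. Such a $v$ is within $\Delta'=\Delta+(c+1)\|\theta\|$ of $s(i)$ for some break $i$. Take $L$ from the claim for $L'=\Delta'+C$, and take $R(\Delta)$ from (B3) for $(1,L+\Delta')$-types. If the same word is centred at $w\ge I$, then $w-s(j)=v-s(i)$ for a break $j$ such that the claim applies to $i$ and $j$. By \eqref{eq:offset} and \eqref{eq:C}, $v-t(D(i))=w-t(D(j))$, and this number has absolute value at most $L'$. Applying $\eta$ to the equal words at $D(i)$ and $D(j)$ gives $e'_v=e'_w$.

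It remains to treat positions far from breaks. Put $\Delta_1=\Delta_0+P$ and $R_1=R(\Delta_1)+\Delta_1$. By compactness there are $N\ge\Delta_1$ and $I$ with the following property: if $v_2>v_1\ge I$ are consecutive breaks of $e$ and $v_2-v_1>N$, then $\sigma^{v_1}e$ agrees on $[-R_1,R_1]$ with some $y\in F\cap\omega(e)$. Since we know $F\cap\omega(e)$, we can find $N$ and $I$ using Theorem \ref{thm:CT}.

Write $y=\lim\sigma^{w_k}e$ with $w_k\to\infty$, so that $\Phi(y)=\lim\sigma^{w_k}e'$. The defining property of $R(\Delta_1)$ gives $e'_{v_1+x}=\Phi(y)_x$ for $\Delta_0<x\le\Delta_0+P$. The point $\Phi(y)$ has no breaks beyond $\Delta_0$. So beyond $\Delta_0$ it equals $\Phi(\bar y)$, where $\bar y$ is the periodic point that agrees with $y$ at positive positions. Also $e'$ has no breaks in $(v_1+\Delta_0,v_2-\Delta_0)$. Hence $e'_v=\Phi(\sigma^{v-v_1}\bar y)_0$ for all $v$ in this interval, and the periodic point $\sigma^{v-v_1}\bar y$ is determined by $e[v,v+P)$. Thus $R_0=R(N)+N+P$ satisfies (1).
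\end{proof}

\subsection{Computing $\Conj(X_\theta,X_\eta)$}

Part (2) of Theorem \ref{thm:radius} is a bounded balance condition. Its use below to verify an equality of sequences follows the idea of Culik and Harju \cite{CH}.

\begin{proposition}\label{prop:pointed}
Given $e\in E_X$ and $e'\in E_Y$, one can decide whether a conjugacy $\Phi:\cl e\to\cl{e'}$ takes $e$ to $e'$, and if so compute it.
\end{proposition}

\begin{proof}
This is trivial if either point is periodic, so suppose that neither is. We first either show that $\Phi$ does not exist, or find a block code $f_+$ and a number $I$ such that $f_+(e)$ agrees with $e'$ on $[I,\infty)$.

If one right tail is eventually periodic, then $\Phi$ can exist only if both are, with the same least period, and then $f_+$ can be written down. Otherwise, compute the powers and the constants of Theorem \ref{thm:radius}. These computations terminate whether or not $\Phi$ exists, and if the growth rates admit no $p,q$ as in Proposition \ref{prop:rates}, then it does not. For each code $f$ of radius $R_0$, put $y=f(e)$. Since $t(I)>I$, the points $y$ and $e'$ agree on $[I,\infty)$ if and only if they agree on $[I,t(I))$ and
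\begin{equation}\label{eq:test}
\eta\big(y[I,\infty)\big)=y[t(I),\infty).
\end{equation}
Both $\eta(y_v)$ and $y[s(v),s(v+1))$ are determined by $e[v-R_0,v+R_0]$. So a finite automaton reading $e$ can generate the two sides of \eqref{eq:test}, after allowing for the known word between $s(I)$ and $t(I)$. It stores the word by which one side is ahead, and rejects if it finds a mismatch or if this word becomes longer than $B$. Acceptance is decidable by Theorem \ref{thm:CT}. Any code passing both tests can serve as $f_+$. If $\Phi$ exists then some code passes, by Theorem \ref{thm:radius}.

Reversing all words, we treat the left tails in the same way and obtain $f_-$. We claim that $\sigma^ke\mapsto\sigma^ke'$ extends continuously to $\cl e$ if and only if
\begin{itemize}
\item[(i)] $f_+=f_-$ on $\alpha(e)\cap\omega(e)$, and
\item[(ii)] $f_+(e)=e'$ if $e\in\omega(e)$, and $f_-(e)=e'$ if $e\in\alpha(e)$.
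\end{itemize}
An extension must equal $f_+$ on $\omega(e)$ and $f_-$ on $\alpha(e)$, so the conditions are necessary. If $e\in\alpha(e)\cup\omega(e)$, then (ii) provides the extension. Otherwise the points of the orbit of $e$ are isolated in $\cl e$, and by (i) these formulae define a continuous extension.

Condition (i) is decidable, because we can list the transitive subshifts of $\alpha(e)\cap\omega(e)$ and compute their languages. Condition (ii) asks that $f_+$ and $f_-$ agree on one tail of $e$, together with finitely many equalities of letters, so it is decidable by Theorem \ref{thm:CT}. For the same reason we can test whether any given block code takes $e$ to $e'$, and so find the extension when it exists. Finally, $\Phi$ exists exactly when this procedure succeeds both for $(e,e')$ and for $(e',e)$.
\end{proof}

For a shift $Z$, let $H(Z)$ be the group of automorphisms of $Z$ that act on each transitive subshift as a power of $\sigma$. Suppose that $Z\subset X$. Then $Z$ is the union of its finitely many transitive subshifts $C$, so maps that are continuous on each $C$ and agree on intersections define a continuous map on $Z$. Hence $H(Z)$ is the group of tuples $(k_C)$, with $k_C\in\Z$ for infinite $C$ and $k_C\in\Z/|C|\Z$ for finite $C$, such that for $C_1\subset C_2$,
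\begin{equation}\label{eq:H}
k_{C_2}=k_{C_1}\ \text{ if $C_1$ is infinite},\qquad k_{C_2}\equiv k_{C_1}\pmod{|C_1|}\ \text{ if $C_1$ is finite}.
\end{equation}

\begin{theorem}\label{thm:conj}
Let $\theta$ and $\eta$ be arbitrary substitutions, and let $Z\subset X_\theta$ and $Z'\subset X_\eta$ be subshifts, for example $X_\theta$ and $X_\eta$ themselves. There is an algorithm that decides whether $(Z,\sigma)$ and $(Z',\sigma)$ are topologically conjugate. It produces finitely many block codes $\Phi_1,\dots,\Phi_r$, with $r\ge0$, such that
\[
\Conj(Z,Z')=\bigcup_{i=1}^r\Phi_i\circ H(Z).
\]
\end{theorem}

\begin{proof}
Let $C\subset Z$ and $C'\subset Z'$ be transitive. By Proposition \ref{prop:atyp} and Lemma \ref{lem:E}, $C=\cl e$ for an atypical $e\in E_X$. Any conjugacy $C\to C'$ takes $e$ to an atypical point, hence to a shift of a point of $E_Y$. Applying Proposition \ref{prop:pointed} to all pairs in $E_X\times E_Y$, we obtain a finite set $\Gamma(C,C')$ of conjugacies that represents $\Conj(C,C')$ up to powers of $\sigma$.

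A conjugacy $Z\to Z'$ induces an isomorphism $\pi$ between the sets of transitive subshifts, ordered by inclusion. On each $C$ it equals $\sigma^{k_C}g_C$ for some $g_C\in\Gamma(C,\pi C)$ and $k_C\in\Z$, and
\begin{equation}\label{eq:glue}
\sigma^{k_{C_2}}g_{C_2}=\sigma^{k_{C_1}}g_{C_1}\ \text{ on }C_1\qquad\text{whenever }C_1\subset C_2.
\end{equation}
Conversely, suppose that $\pi$, $(g_C)$ and $(k_C)$ satisfy \eqref{eq:glue}. All of these maps that are defined at a point $z$ agree there with the one attached to $\cl z$. So they define a continuous map $Z\to Z'$. Their inverses fit together in the same way, so this map is a conjugacy.

There are finitely many choices of $\pi$ and $(g_C)$. For each, \eqref{eq:glue} asks that a known block code $g_{C_2}g_{C_1}^{-1}$, of radius $\rho$ say, equal $\sigma^k$ on $\pi C_1$, where $k=k_{C_1}-k_{C_2}$. If $C_1$ is finite, the set of such $k$ is empty or a residue class modulo $|C_1|$, and we can compute it. If $C_1$ is infinite there is at most one such $k$, and $|k|\le\rho$. For otherwise every word of length $|k|+\rho$ in $\pi C_1$ would extend uniquely on one fixed side, and $\pi C_1$ would be finite. So we can find $k$, or show that there is none.

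Thus \eqref{eq:glue} is an explicit system of linear equations and congruences over $\Z$, which we can solve. Its homogeneous part is \eqref{eq:H}. We take one $\Phi_i$ from each solvable system.
\end{proof}

\begin{corollary}\label{cor:eq}
Given substitutions $\theta$ and $\eta$, one can decide whether $X_\theta=X_\eta$, whether $X_\theta\subset X_\eta$, and whether $X_\theta$ is conjugate to a subshift of $X_\eta$.
\end{corollary}

\begin{proof}
We have $X_\theta\subset X_\eta$ if and only if, for each transitive $C\subset X_\theta$, some member of some $\Gamma(C,C')$ equals a power of $\sigma$ on $C$. We have just seen how to decide this. For the last problem, apply Theorem \ref{thm:conj} to each of the finitely many subshifts of $X_\eta$.
\end{proof}

\begin{example}
For $k\geq 0$, let $\theta_k(a)=0ab0^k$, $\theta_k(b)=b00$ and $\theta_k(0)=0$. Then $X_{\theta_k}$ has quadratic complexity. It consists of the three atypical orbits of
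\[
\cdots000\cdots,\qquad\cdots00b00\cdots,\qquad\cdots00\,a\,b0^k\,b0^{k+2}\,b0^{k+4}\cdots.
\]
A conjugacy $X_{\theta_k}\to X_{\theta_l}$ acts on the second orbit as a power of $\sigma$. So it preserves all long distances between consecutive $b$'s, and $k\equiv l\pmod 2$. Conversely, replacing $ab0^k$ by $0^{k+1}a$ is a conjugacy $X_{\theta_k}\to X_{\theta_{k+2}}$. These shifts therefore form two conjugacy classes, although they all have the same proper subshifts.
\end{example}

\subsection{Computing $\Aut(X_\theta,\sigma)$}

\begin{theorem}\label{thm:aut}
Let $\theta$ be an arbitrary substitution and $Z$ a subshift of $X_\theta$. Let $d$ be the number of classes of infinite transitive subshifts of $Z$, under the equivalence relation generated by inclusion. Then $H(Z)$ is a finitely generated abelian group of rank $d$, and it is normal and of finite index in $\Aut(Z,\sigma)$. There is an algorithm that computes a finite presentation of $\Aut(Z,\sigma)$, with generators given as block codes. If $Z$ is transitive, then $\Aut(Z,\sigma)/\langle\sigma\rangle$ is finite.
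\end{theorem}

\begin{proof}
The rank and a presentation of $H(Z)$ can be read from \eqref{eq:H}. If $Z$ is transitive then $H(Z)=\langle\sigma\rangle$. Automorphisms permute the transitive subshifts and commute with $\sigma$, so $H(Z)$ is normal. Theorem \ref{thm:conj}, with $Z'=Z$, shows that the index is finite and provides coset representatives. As in its proof, we can decide whether an automorphism belongs to $H(Z)$, and if so find its tuple $(k_C)$. So we can compute the action of the representatives on $H(Z)$, and write each product of two representatives as a representative times an element of $H(Z)$. These relations complete the presentation.
\end{proof}

\begin{example}
Let $\theta(0)=000$ and $\theta(i)=i0i$ for $1\le i\le d$. Then $X_\theta$ is a union of $d$ conjugate transitive shifts, any two of which meet only in the point $\cdots000\cdots$. Each has exactly one orbit with a first non-zero letter, and this orbit is dense in it. An automorphism must permute these $d$ orbits, so $\Aut(X_\theta,\sigma)\cong\Z^d\rtimes S_d$.
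\end{example}

\subsection{Erasing morphisms}

If $\theta(a)$ is allowed to be empty, $X_\theta$ is defined as before, and its language is still decidable \cite{BPR}. The following proposition therefore extends Theorems \ref{thm:conj} and \ref{thm:aut} and Corollary \ref{cor:eq} to this setting. Its proof adapts the usual way of removing erasure \cite{CN} so that the resulting coding is injective.

\begin{proposition}\label{prop:erase}
Given a morphism $\theta:\A^*\to\A^*$, one can compute a substitution $\zeta$ and a conjugacy from $X_\theta$ onto a subshift of $X_\zeta$.
\end{proposition}

\begin{proof}
Call a letter \emph{mortal} if some power of $\theta$ erases it. If all letters are mortal then $X_\theta$ is empty. Otherwise add a letter $*\mapsto *u$, where $u$ contains every letter of $\A$. The infinite fixed point $x=*\,u\,\theta(u)\cdots$ contains every $\theta^n(a)$. It suffices to construct $\zeta$, and a fixed point $x'$ obtained by iterating $\zeta$ on a letter, such that $x$ and $x'$ are images of each other under block codes, apart from finite prefixes.

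Pass to a power of $\theta$ that erases every mortal letter. Write $x=a_0w_0a_1w_1\cdots$, where the $a_i$ are the immortal letters. The $w_i$ have bounded length, because $x=\theta(a_0)\theta(a_1)\cdots$ and each $\theta(a_i)$ contains an immortal letter. The sequence of triples $b_i=(a_i,w_i,a_{i+1})$ is fixed by the substitution $\xi$ that sends $(a,w,a')$ to the list of triples of $\theta(aa')$ that start in $\theta(a)$. Pass to a power of $\xi$ satisfying (N2).

Call a bounded letter \emph{transient} if $\xi$ does not fix it. A transient $b_i$ lies in the image of a growing letter, and so is within $\|\xi\|$ of a growing letter. Give position $i$ the height $|a_iw_i|$. Then lower the height of each transient position to $1$, adding the difference to the nearest growing position, with ties resolved to the left. The new heights depend on a bounded window of $(b_i)$. Recode $(b_i)$ by centred windows of this size, padding on the left with a new fixed letter. The result is fixed by a substitution $\xi'$, and height is now a function $h$ of the letter.

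After passing to a power, the total height of $\xi'(b)$ is at least $h(b)$ for every $b$. Indeed, the inequality can be made strict when the central letter of $b$ is growing, it is an equality when that letter is fixed, and $h(b)=1$ otherwise. Replace each letter $b$ by the word $(b,1)\cdots(b,h(b))$, and call the resulting sequence $x'$. Define $\zeta$ by cutting the replacement of $\xi'(b)$ into $h(b)$ non-empty words, all but the first of length one. Then $x'$ is obtained by iterating $\zeta$ on its first letter. The $i$-th blocks of $x$ and $x'$ begin at positions whose difference is determined by a bounded window of $(b_i)$. This gives the required block codes.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bar} L.~Bartholdi. Automatic actions I. Bounded automata and orbits. arXiv:2606.08101, 2026.

\bibitem{BPR} M.-P.~B\'eal, D.~Perrin, and A.~Restivo. Decidable problems in substitution shifts. \emph{J. Comput. System Sci.}, 143, 2024. arXiv:2112.14499.

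\bibitem{BSTY} V.~Berth\'e, W.~Steiner, J.~M. Thuswaldner, and R.~Yassawi. Recognizability for sequences of morphisms. \emph{Ergodic Theory Dynam. Systems}, 39:2896--2931, 2019.

\bibitem{CT} O.~Carton and W.~Thomas. The monadic theory of morphic infinite words and generalizations. \emph{Inform. and Comput.}, 176:51--65, 2002.

\bibitem{CN} J.~Cassaigne and F.~Nicolas. Quelques propri\'et\'es des mots substitutifs. \emph{Bull. Belg. Math. Soc. Simon Stevin}, 10:661--676, 2003.

\bibitem{CI} S.~Constantinescu and L.~Ilie. The Lempel--Ziv complexity of fixed points of morphisms. \emph{SIAM J. Discrete Math.}, 21:466--481, 2007.

\bibitem{CDK} E.~M. Coven, F.~M. Dekking, and M.~S. Keane. Topological conjugacy of constant length substitution dynamical systems. \emph{Indag. Math.}, 28:91--107, 2017.

\bibitem{CQY} E.~M. Coven, A.~Quas, and R.~Yassawi. Computing automorphism groups of shifts using atypical equivalence classes. \emph{Discrete Anal.}, 2016:3.

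\bibitem{CH} K.~Culik II and T.~Harju. The $\omega$-sequence equivalence problem for D0L systems is decidable. \emph{J. ACM}, 31:282--298, 1984.

\bibitem{CK} V.~Cyr and B.~Kra. The automorphism group of a shift of linear growth: beyond transitivity. \emph{Forum Math. Sigma}, 3:e5, 2015.

\bibitem{DDMP} S.~Donoso, F.~Durand, A.~Maass, and S.~Petite. On automorphism groups of low complexity subshifts. \emph{Ergodic Theory Dynam. Systems}, 36:64--95, 2016.

\bibitem{Dur} F.~Durand. Cobham's theorem for substitutions. \emph{J. Eur. Math. Soc.}, 13:1799--1814, 2011.

\bibitem{DL} F.~Durand and J.~Leroy. Decidability of the isomorphism and the factorization between minimal substitution subshifts. \emph{Discrete Anal.}, 2022:7.

\bibitem{EPSW} G.~Everest, A.~van der Poorten, I.~Shparlinski, and T.~Ward. \emph{Recurrence Sequences}. Amer. Math. Soc., 2003.

\bibitem{Fag} I.~Fagnot. Sur les facteurs des mots automatiques. \emph{Theoret. Comput. Sci.}, 172:67--89, 1997.

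\bibitem{KS} K.~Klouda and \v S.~Starosta. An algorithm for enumerating all infinite repetitions in a D0L-system. \emph{J. Discrete Algorithms}, 33:130--138, 2015.

\bibitem{Pan} J.-J.~Pansiot. Complexit\'e des facteurs des mots infinis engendr\'es par morphismes it\'er\'es. In \emph{ICALP 1984}, Lecture Notes in Comput. Sci. 172, pages 380--389. Springer, 1984.

\bibitem{ST} V.~Salo and I.~T\"orm\"a. Block maps between primitive uniform and Pisot substitutions. \emph{Ergodic Theory Dynam. Systems}, 35:2292--2310, 2015.

\bibitem{SS} A.~Salomaa and M.~Soittola. \emph{Automata-Theoretic Aspects of Formal Power Series}. Springer, 1978.

\end{thebibliography}

\end{document}
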